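\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Pot}{\mathcal{P}}
\newcommand{\Hess}{\mathbf{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\detp}{\det\nolimits_+}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\title{The mean dimension of spaces of Brody maps in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the mean dimension of the space of $1$-Lipschitz holomorphic maps from
$\C^n$ to $\PP^N$, for all $n$ and $N$: it is $2(N+1)$ times the largest volume density
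of such maps. This problem of Gromov had been solved only for $n=1$.
The formula extends to all smooth compact toric targets.
The upper bound comes from the growth of homogeneous coordinates.
For the lower bound, we show that the line bundles pulled back by a typical map have
Gaussian sections, and we deform the map by their translates.
\end{abstract}

\section*{Introduction}

Mean dimension counts the parameters of an infinite-dimensional dynamical system per unit
volume of the acting group. Among the systems for which Gromov introduced it are the spaces
of holomorphic maps with bounded derivative from $\C^n$ to a compact Hermitian
manifold~$X$ \cite[Chapter~3]{Gro}.

We call them \emph{Brody maps}, and write $\B_c(X)$ for the space of those with
$\norm{df}\le c$ in operator norm. It is compact for locally uniform convergence, and
$\C^n$ acts on it by $a\cdot f=f(a+\cdot)$. Put $Q_R=[0,R]^{2n}\subset\C^n$ and
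\[
d_R(f,g)=\sup_{z\in Q_R}d_X(f(z),g(z)).
\]
The mean dimension of a closed invariant set $M\subset\B_c(X)$ is
\[
\mdim(M)=\lim_{\e\to0}\lim_{R\to\infty}\frac{\dim_\e(M,d_R)}{R^{2n}},
\]
where $\dim_\e$ is the least dimension of a polyhedron to which the space maps
continuously with fibres of diameter at most $\e$. We set $\beta_n(X)=\mdim(\B_1(X))$.

Gromov's estimates left the problem of computing this number, first of all for $\PP^N$.
For curves it is solved: Matsuo and Tsukamoto proved the sharp lower bound on
$\beta_1(\PP^N)$ \cite{MT}, and Tsukamoto the matching upper bound \cite{T-mdim}.
Both proofs make a curve non-degenerate by gluing rational curves into it at isolated
points, an operation which is not available in several variables. To my knowledge, no
formula for a positive $\beta_n(X)$ was known when $n\ge2$.

\medskip

We solve the problem in all dimensions. Give $\PP^N$ the Fubini--Study form $\omega$ for
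which lines have area $1$, and define the \emph{largest volume density}
\[
\rho(n,N)=\lim_{R\to\infty}\ \sup_{f\in\B_1(\PP^N)}\ \frac1{R^{2n}}
\int_{Q_R}\frac{(f^*\omega)^n}{n!}\ \in[0,1].
\]

\begin{thm}\label{thm:proj}
For all $n,N\ge1$ we have $\beta_n(\PP^N)=2(N+1)\,\rho(n,N)$.
\end{thm}

No closed expression for $\rho$ is known, even when $n=N=1$. Tsukamoto showed that
$\rho(1,N)$ is smaller than $1$ and tends to $1$ \cite{T-pack}. We find the rate,
which determines $\beta_n(\PP^N)$ up to an error exponentially small in $N^{1/n}$.

\begin{thm}\label{thm:rate}
If $N<n$, then $\beta_n(\PP^N)=0$. There are constants $C_n>c_n>0$ such that, for all
$N\ge n$,
\[
e^{-C_nN^{1/n}}\le 1-\frac{\beta_n(\PP^N)}{2(N+1)}\le e^{-c_nN^{1/n}} .
\]
\end{thm}

Next, let $X$ be a smooth compact toric variety with any Hermitian metric. Choose closed
real $(1,1)$-forms $\theta_1,\dots,\theta_m$ representing the classes of its invariant
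prime divisors. On $\C^n$ we identify the form $\frac{\ii}2\sum u_{jl}\,dz_j\wedge d\bar z_l$
with the Hermitian matrix $u$. An invariant probability measure $\mu$ on $\B_c(X)$ then has
\emph{mean curvatures}
\[
A_i(\mu)=\int (f^*\theta_i)(0)\,d\mu(f),
\]
which by Stokes' formula depend only on the classes of the $\theta_i$.
Let $\detp A$ be the product of the positive parts of the eigenvalues of $A$, and put
\[
v(M)=\sup\Big\{\sum_{i=1}^m\detp A_i(\mu)\ \Big|\ \mu\text{ ergodic and carried by }M\Big\}.
\]

\begin{thm}\label{thm:toric}
For every smooth compact toric variety $X$ and every $n\ge1$, we have
$\beta_n(X)=2\,v(\B_1(X))$.
\end{thm}

Both formulas come from a statement about arbitrary invariant sets. Denote by $M^\e$ the
set of holomorphic maps $g:\C^n\to X$ such that $\sup_{\C^n}d_X(f,g)\le\e$ for some $f\in M$.

\begin{thm}\label{thm:local}
Let $X$ be a smooth compact toric variety, and let $M\subset\B_c(X)$ be non-empty, closed
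and invariant. Then:
\begin{itemize}
\item $\mdim(M)\le 2v(M)$;
\item $\mdim(M^\e)\ge 2v(M)$ for all sufficiently small $\e>0$.
\end{itemize}
\end{thm}

The starting point is an idea of da Costa \cite[\S3]{dC}. He observed that the line bundle
pulled back by an elliptic function has a nowhere vanishing section of Gaussian norm.
Adding small combinations of its translates to a homogeneous coordinate gives a family
of Brody curves of positive mean dimension. We show that periodicity can be replaced
by ergodicity, in any dimension, and that the translates, multiplied by polynomials,
account for the whole mean dimension. The upper bound follows the two steps of his
treatment of Hopf surfaces: we bound the growth of lifts, then discretize them.

Several other ideas are borrowed. Embedding balls of sections concentrated on a cube is
the scheme of \cite{MT}. The use of metric mean dimension for the upper bound is from
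\cite{T-mdim}, and that of invariant measures on Brody curves from \cite{T-rand}.
The remaining sources are given where they are used.

\section{Preliminaries}

\subsection{Brody maps}

We need the Schwarz lemma in the form given for curves in \cite[\S1.1]{dC}.

\begin{lem}\label{lem:schwarz}
For all $c,\alpha>0$ there is $\e>0$ such that $\B_c(X)^\e\subset\B_{c+\alpha}(X)$.
\end{lem}

\begin{proof}
Otherwise, after translating, there are $f_j\in\B_c(X)$ and holomorphic maps $g_j$ with
$\sup d_X(f_j,g_j)\to0$ and $\norm{dg_j(0)}>c+\alpha$. Along a subsequence both converge
locally uniformly to some $f\in\B_c(X)$. The derivatives converge too, which is absurd.
\end{proof}

Thus, for small $\e$, the set $M^\e$ is a closed invariant subset of $\B_{c+1}(X)$.

\medskip

From now on $X$ is toric. By \cite{Cox}, it is the base of a holomorphic principal bundle
$W\to X$, $Z\mapsto[Z]$, where $W$ is open in $\C^m$ and the group is a subtorus $G$ of
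$(\C^*)^m$. The coordinate $Z_i$ defines the $i$-th invariant divisor. For $\PP^N$ these
are the usual homogeneous coordinates.

The vectors $(\log|g_i|^2)_i$, for $g\in G$, form a linear subspace
$\mathfrak a\subset\R^m$, and $\mathfrak a\otimes\C$ is the Lie algebra of $G$.
A partition of unity on $X$ gives a smooth proper map $\nu:W\to\mathfrak a$ with
\[
\nu_i(gZ)=\nu_i(Z)+\log|g_i|^2 .
\]
We take for $\theta_i$ the form on $X$ induced by $\frac{\ii}{2\pi}\partial\bar\partial\nu_i$.
For $Z\in W$ and $w\in\C^m$ put
\[
|w|_Z=\max_i|w_i|\,e^{-\nu_i(Z)/2},
\]
so that $|gw|_{gZ}=|w|_Z$. Every orbit meets the compact set $W_0=\nu^{-1}(0)$. Fix
$\e_0>0$ such that the closed $\e_0$-neighbourhood $W_1$ of $W_0$, for the maximum norm,
lies in $W$. By invariance there is $C_0$ such that
\begin{equation}\label{eq:lip}
|Z|_Z\le C_0,\qquad\text{and}\qquad
d_X([Z+w],[Z])\le C_0|w|_Z\quad\text{if }|w|_Z\le\e_0 .
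\end{equation}

For a real function $\varphi$ on $\C^n$ write
$\Hess\varphi=\frac1\pi(\partial_j\bar\partial_l\varphi)$. For a Hermitian matrix $A$ write
$A(z,w)=\sum A_{jl}z_j\bar w_l$ and $A[z]=A(z,z)$, so that $\Hess(\pi A[z])=A$.

Line bundles on $\C^n$ are trivial, so a holomorphic map $f:\C^n\to X$ has a holomorphic
lift $F:\C^n\to W$, and $\Hess(\nu_i\circ F)=f^*\theta_i$. Conversely, \emph{any
$\varphi:\C^n\to\mathfrak a$ with $\Hess\varphi_i=f^*\theta_i$ for all $i$ equals
$\nu\circ F$ for some lift $F$}. Indeed, for an arbitrary lift,
$\varphi-\nu\circ F=2\re h$ with $h:\C^n\to\mathfrak a\otimes\C$ holomorphic, and we
replace $F$ by $e^hF$.

\subsection{Potentials}

Let $p_t$ be the kernel of $e^{t\Delta}$ on $\C^n=\R^{2n}$. Given a bounded, smooth, closed
real $(1,1)$-form $u$, put $b=4\pi\tr u$, $u_t=p_t*u$ and $b_t=p_t*b$.
Locally $u=\Hess\varphi$ and $b=\Delta\varphi$. Hence $\Hess b=\Delta u$, and
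\begin{equation}\label{eq:heat}
\Hess b_t=\partial_tu_t .
\end{equation}
Let $Jb_t$ be the Taylor polynomial of degree $2$ of $b_t$ at $0$, and let
\[
J'b_t(z)=b_t(0)+db_t(0)z+\re\sum_{j,l}\partial_j\partial_lb_t(0)\,z_jz_l
\]
be its pluriharmonic part. Define
\[
\Pot u(z)=-\int_0^1b_t(z)\,dt-\int_1^\infty(b_t-Jb_t)(z)\,dt+\pi\,u_1(0)[z].
\]

\begin{lem}\label{lem:pot}
The linear operator $\Pot$ has the following properties.
\begin{enumerate}
\item[(i)] $\Pot u(z)$ is the integral of $u$ against a matrix-valued kernel $\kappa_z$,
and $z\mapsto\kappa_z$ is locally Lipschitz with values in $L^1(\C^n)$.
\item[(ii)] $\Hess\Pot u=u$.
\item[(iii)] $\Pot u(z)=R^2\,\Pot\big(u(R\,\cdot)\big)(z/R)+\int_1^{R^2}J'b_t(z)\,dt$
for all $R\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\norm{\nabla^jp_t}_{L^1}=O(t^{-j/2})$. Using $j\le1$ for $t\le1$, and Taylor's
formula with $j=3$ for $t\ge1$, we get (i). By \eqref{eq:heat}, in the sense of distributions,
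\[
\Hess\Pot u=(u-u_1)-\lim_{T\to\infty}\big(u_T-u_T(0)-u_1+u_1(0)\big)+u_1(0).
\]
This is $u$, since $\nabla u_T\to0$ uniformly. Finally, a change of variable gives
\[
R^2\,\Pot\big(u(R\,\cdot)\big)(z/R)
=-\int_0^{R^2}b_t(z)\,dt-\int_{R^2}^\infty(b_t-Jb_t)(z)\,dt+\pi\,u_{R^2}(0)[z].
\]
As $Jb_t-J'b_t=\pi\,\partial_tu_t(0)[z]$ by \eqref{eq:heat}, this proves (iii).
\end{proof}

By linearity, $(\Pot f^*\theta_i)_i$ takes its values in $\mathfrak a$. So it equals
$\nu\circ F$ for a lift $F$ of $f$, which we call \emph{normalized}. By (i) and the
properness of $\nu$, the normalized lifts of the maps of $\B_c(X)$ send any given ball
into a fixed compact subset of $W$. They therefore form a normal family.

\subsection{Mean dimension}

Rescaling the source gives $\mdim(\B_c(X))=c^{2n}\beta_n(X)$. With Lemma~\ref{lem:schwarz},
this shows that Theorem~\ref{thm:local} implies Theorem~\ref{thm:toric}: for every $\alpha>0$,
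\[
\beta_n(X)\le2v(\B_1(X))\le(1+\alpha)^{2n}\beta_n(X).
\]

Lower bounds rest on Gromov's lemma \cite[p.~333]{Gro}: a closed ball of radius $r$ in a
real normed space of dimension $D$ has $\dim_\e=D$ for all $\e<r$.

For upper bounds, let $\#(M,d_R,\e)$ be the least number of sets of $d_R$-diameter at most
$\e$ which cover $M$. Tiling a large cube by translates of $Q_R$ shows that
\begin{equation}\label{eq:inf}
S(M,\e):=\lim_{R\to\infty}\frac{\log\#(M,d_R,\e)}{R^{2n}}
=\inf_{R>0}\frac{\log\#(M,d_R,\e)}{R^{2n}} .
\end{equation}
The theorem of Lindenstrauss and Weiss \cite[Theorem~4.2]{LW}, applied to the action of
$\Z^{2n}$ (see \cite{Li} for general amenable groups), states that
\begin{equation}\label{eq:LW}
\mdim(M)\le\liminf_{\e\to0}\frac{S(M,\e)}{|\log\e|}.
\end{equation}

We also use the ergodic theorems for $\R^{2n}$ (\cite{Wie}, \cite[\S7.1]{JKO}). Let $\mu$
be an invariant probability measure, let $y\in L^2(\mu)$, and put
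$P_ty(f)=\int p_t(z)\,y(z\cdot f)\,dz$.
\begin{itemize}
\item As $t\to\infty$, $P_ty$ tends to the conditional expectation of $y$ on the invariant
sets, in $L^2$ and almost everywhere. (The operator $P_t$ is a mixture of averages over
centred balls, to which Wiener's theorems apply.)
\item If $\mu$ is ergodic and $y$ is bounded, then for almost every $f$ the functions
$z\mapsto y(Rz\cdot f)$ tend to $\int y\,d\mu$, weak-$*$ in $L^\infty(\C^n)$, as $R\to\infty$.
\end{itemize}

\section{Lifts}

We prove the first part of Theorem~\ref{thm:local}. At scale $R$, the coordinates of a
Brody map are holomorphic functions bounded by weights $e^{R^2\psi_i/2}$, and finitely many
profiles $\psi$ suffice up to a small error. We count these functions with precision about
$e^{-\eta R^2}$. Formula \eqref{eq:inf} allows us to tie the precision to the scale in this way.

Fix $0<\tau<1/4$, and put $v=v(M)$ and $\Omega=(-\tau,1+\tau)^{2n}$. In this section $C$
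denotes constants which depend only on $n$, $c$, $X$ and $\nu$.

\subsection{Growth}

\begin{lem}\label{lem:profile}
For every $\delta>0$ there is a finite set $\Psi$ of smooth maps $\psi:\C^n\to\R^m$ with
\[
\norm{\Hess\psi_i}\le C,\qquad\int_\Omega\sum_i\detp\Hess\psi_i\le(v+\tau)\,|\Omega|,
\]
which has the following property. For all large $R$ and all $f\in M$, there are
$\psi\in\Psi$ and a lift $F$ of $f(R\,\cdot)$ such that
\begin{equation}\label{eq:profile}
|\nu_i\circ F-R^2\psi_i|\le\delta R^2\quad\text{on }\Omega,\text{ for all }i.
\end{equation}
\end{lem}

\begin{proof}
For each integer $\ell\ge1$, the function
$\Gamma_\ell(f)=\sum_i\detp\big((p_\ell*f^*\theta_i)(0)\big)$ is continuous on $M$.
We claim that there is $\ell_0$ such that, for all $R\ge\ell_0$ and $f\in M$,
\begin{equation}\label{eq:average}
\frac1{|\Omega|}\int_\Omega\Gamma_\ell(Rz\cdot f)\,dz\le v+\tau
\quad\text{for some }\ell\le\ell_0 .
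\end{equation}
If not, there are $R_j\ge j$ and $f_j\in M$ for which the inequality fails for all
$\ell\le j$. Push the normalized Lebesgue measure of $\Omega$ forward by
$z\mapsto R_jz\cdot f_j$. A limit $\mu$ of these measures is invariant, and
$\int\Gamma_\ell\,d\mu\ge v+\tau$ for all $\ell$. But by the ergodic theorem this integral
tends, as $\ell\to\infty$, to the mean of $\sum\detp A_i$ over the ergodic components of
$\mu$. That mean is at most $v$, which proves the claim.

For $R\ge\ell_0$ and $f\in M$, put $u_i=(f^*\theta_i)(R\,\cdot)$ and
$\varphi^{f,R}=(\Pot u_i)_i$. The map $f(R\,\cdot)$ has a lift $F$ with
$\nu\circ F=R^2\varphi^{f,R}$. With $\ell$ as in \eqref{eq:average}, set
\[
\psi^{f,R}_i=\varphi^{f,R}_i+4\pi\int_0^{\ell/R^2}p_t*\tr u_i\;dt .
\]
By \eqref{eq:heat}, $\Hess\psi_i^{f,R}=(p_\ell*f^*\theta_i)(R\,\cdot)$. So $\psi^{f,R}$ is
smooth and satisfies the two bounds in the statement. Moreover
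$|\psi^{f,R}-\varphi^{f,R}|\le C\ell_0/R^2\le\delta/2$ for $R\ge R_1$, say.

By Lemma~\ref{lem:pot}(i), the maps $\varphi^{f,R}$ with $f\in M$ and $R\ge R_1$ are
uniformly bounded and equicontinuous on $\overline\Omega$. Choose a finite $\delta/2$-net
among them, and let $\Psi$ consist of the corresponding maps $\psi^{f,R}$.
\end{proof}

\subsection{Discretization}

Choose a smooth $\chi:\Omega\to[0,1]$, equal to $1$ on $Q_1$, with compact support $K$.
Choose $\eta>0$ with $2\eta\norm{\Hess\chi}\le\tau$, and apply Lemma~\ref{lem:profile} with
$\delta=\tau\eta$. Write $k=R^2$. Since $\Psi$ is finite, we may fix $\psi\in\Psi$ and let
$k$ tend to infinity.

Put $w_i=\psi_i-2\eta\chi$. Let $\mathcal H_i$ be the Hilbert space of holomorphic functions
on $\Omega$ with norm $\norm s_i^2=\int_\Omega|s|^2e^{-kw_i}$. For large $k$,
\begin{equation}\label{eq:morse}
|s(z)|^2e^{-kw_i(z)}\le k^n\big(\detp\Hess\psi_i(z)+C\tau\big)\norm s_i^2
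\qquad(z\in K,\ s\in\mathcal H_i).
\end{equation}
This is Berman's local Morse inequality \cite{Ber}, whose proof we recall. Let $B$ be the
sum of $2\tau I$ and the positive part of $\Hess\psi_i(z)$, so that
$B\ge\Hess w_i(z)+\tau I$. By Taylor's formula there is $r>0$, independent of $z\in K$ and
smaller than the distance from $K$ to $\partial\Omega$, such that
\[
w_i(z+\zeta)\le w_i(z)+2\re q(\zeta)+\pi B[\zeta]\qquad(|\zeta|\le r),
\]
where $q$ is a holomorphic polynomial with $q(0)=0$. Apply the submean inequality to
$|s(z+\zeta)e^{-kq(\zeta)}|^2$ on the circles centred at $0$ in complex lines. It gives
\[
\norm s_i^2\ge|s(z)|^2e^{-kw_i(z)}\int_{|\zeta|\le r}e^{-k\pi B[\zeta]}\,d\zeta .
\]
The last integral is $(1-o(1))/(k^n\det B)$, uniformly in $z$, and
$\det B\le\detp\Hess\psi_i(z)+C\tau$. This proves \eqref{eq:morse}.

We now count eigenvalues, as in Landau's method \cite{Lan}. Define the operator $T_i$ on
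$\mathcal H_i$ by $\langle T_is,s\rangle=\int_K|s|^2e^{-kw_i}$. Then $0\le T_i\le1$, and
\[
\tr T_i=\int_K\ \sup_{\norm s_i=1}|s|^2e^{-kw_i}.
\]
Let $E_i$ be spanned by the eigenvectors with eigenvalue greater than $1-\tau$. By
\eqref{eq:morse} and Lemma~\ref{lem:profile},
\begin{equation}\label{eq:dimE}
\sum_i\dim_\C E_i\le\frac1{1-\tau}\sum_i\tr T_i\le(v+C\tau)\,k^n .
\end{equation}

Let $F$ be a lift satisfying \eqref{eq:profile}. By \eqref{eq:lip} we have
$|F_i|^2e^{-kw_i}\le C_0^2e^{k\delta+2k\eta\chi}$ on $\Omega$. Hence, for $a=Ce^{k\delta/2}$,
\[
\norm{F_i}_i\le a\,e^{k\eta},\qquad
\langle(1-T_i)F_i,F_i\rangle=\int_{\Omega\smallsetminus K}|F_i|^2e^{-kw_i}\le a^2 .
\]
By the second inequality, the component of $F_i$ orthogonal to $E_i$ has norm at most
$a/\sqrt\tau$. Its component in $E_i$ lies in a ball of radius $ae^{k\eta}$, which we cover
by at most $(3e^{k\eta})^{2\dim_\C E_i}$ balls of radius $a$.

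Suppose that, for two such lifts $F$ and $F'$, the components in $E_i$ fall in the same
ball for every $i$. Then $\norm{F_i-F_i'}_i\le4a/\sqrt\tau$. On $Q_1$, where $\chi=1$,
\eqref{eq:morse} and \eqref{eq:profile} give
\[
|F-F'|_F^2\le C\tau^{-1}k^n\,e^{2k\delta-2k\eta}=C\tau^{-1}k^n\,e^{-2(1-\tau)\eta k}.
\]
By \eqref{eq:lip}, for large $R$ the corresponding maps of $M$ satisfy
\[
d_R(f,f')\le\e_R:=e^{-(1-2\tau)\eta k}.
\]
Since $R^{2n}=k^n$, we deduce from \eqref{eq:inf} and \eqref{eq:dimE} that
\[
S(M,\e_R)\le k^{-n}\log\#\Psi+2(v+C\tau)(\eta k+\log3).
\]
Every small $\e$ is of the form $\e_R$. Therefore
\[
\limsup_{\e\to0}\frac{S(M,\e)}{|\log\e|}\le\frac{2(v+C\tau)}{1-2\tau}.
\]
Letting $\tau\to0$ and using \eqref{eq:LW}, we obtain $\mdim(M)\le2v(M)$.

\section{Deformations}

We turn to the second part of Theorem~\ref{thm:local}. As in \cite{dC}, we deform $f=[F]$
into $[F+s]$, where the $s_i$ are bounded sections built from translates of a Gaussian one.
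We must find this section without periodicity, produce enough sections from it, and check
that different sections give quantitatively different maps.

\subsection{Gaussian sections}

\begin{lem}\label{lem:gauss}
Let $\mu$ be an ergodic measure on $\B_c(X)$. For $\mu$-almost every $f$, every lift $F$ of
$f$ and every $i$, there is an entire function $h_i$ such that
\[
\nu_i\circ F(z)-2\re h_i(z)=\pi A_i(\mu)[z]+o(|z|^2)\qquad(|z|\to\infty).
\]
\end{lem}

In other words, $e^{h_i}$ is a section of Gaussian norm up to a factor $e^{o(|z|^2)}$.
The error is an analogue of the correctors of homogenization theory \cite{JKO}.
See also \cite{SWY} for a related construction for planar point processes.

\begin{proof}
Put $u=f^*\theta_i-A_i(\mu)$. The function $\nu_i\circ F-\pi A_i(\mu)[z]-\Pot u$ is
pluriharmonic. So it suffices to show that $\Pot u=\re q+o(|z|^2)$ for a holomorphic
quadratic form $q$.

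For almost every $f$, $u(R\,\cdot)$ tends weak-$*$ to $0$. Apply Lemma~\ref{lem:pot}(iii)
with $R=|z|$. The first term is $o(R^2)$, because the kernels $\kappa_\zeta$ with
$|\zeta|=1$ form a compact subset of $L^1$. Testing $b(\sqrt t\,\cdot)$ against $p_1$ and
$\nabla p_1$ gives $b_t(0)=o(1)$ and $db_t(0)=o(t^{-1/2})$. Hence the affine part of
$\int_1^{R^2}J'b_t(z)\,dt$ is also $o(R^2)$. It remains to see that, for almost every $f$,
the integrals
\[
I_T(f)=\int_1^T\partial_j\partial_lb_t(0)\,dt
\]
converge as $T\to\infty$. Their limits will be the coefficients of $q$.

We have $b(z)=y(z\cdot f)$ for a continuous function $y$ on $\B_c(X)$. Consider the spectral
representation of the unitary action of $\R^{2n}$ on $L^2(\mu)$, with spectral variable
$\xi$. The operator $P_t$ has multiplier $e^{-t|\xi|^2}$. The operator sending $y$ to the
function $f\mapsto\partial_j\partial_lb_t(0)$ has multiplier $-\sigma(\xi)e^{-t|\xi|^2}$,
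where $\sigma$ is a quadratic form. Let $Y\in L^2(\mu)$ be the image of $y$ under the
bounded multiplier $\sigma(\xi)/|\xi|^2$, taken to be $0$ at $\xi=0$. Integrating in $t$ gives
\[
I_T=P_TY-P_1Y .
\]
Almost everywhere this holds for all integers $T$, and $P_TY$ converges by the pointwise
ergodic theorem. The integrand of $I_T$ is $O(1/t)$, so convergence along the integers is
enough.
\end{proof}

\subsection{Translates}

\begin{lem}\label{lem:sections}
Let $A$ be positive definite, let $\varphi=\pi A[z]+o(|z|^2)$ be continuous, and let
$\tau>0$. For all large $R$ there is a finite-dimensional space $V$ of entire functions with
\[
\dim_\C V\ge(1-\tau)\,R^{2n}\det A,
\]
such that for each $s\in V$ the function $|s|e^{-\varphi/2}$ attains its supremum over
$\C^n$ at a point of $Q_R$.
\end{lem}

\begin{proof}
Put $q=\pi A[\,\cdot\,]$ and $k=R^2$, and fix $t>1$ with $t^{-n-1}\ge1-\tau$. By Vitali's
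covering theorem, $Q_1$ contains finitely many disjoint closed ellipsoids
\[
\mathcal E_a=\{q(z-a)\le tr_a\}\qquad(a\in I)
\]
of total volume at least $1/t$. The volume of $\{q\le r\}$ is $r^n/(n!\det A)$, so
$\sum r_a^n/n!\ge(1-\tau)\det A$. Let $V_a$ be the space of functions
\[
s_a(z)=P(z-Ra)\,\exp\big(\pi A(z,Ra)-q(Ra)/2\big),
\]
where $P$ is a polynomial of degree at most $r_ak$. Its dimension is at least
$(r_ak)^n/n!$.

Write $x=q(z-Ra)/(r_ak)$. Then $|s_a(z)|^2e^{-q(z)}=|P(z-Ra)|^2e^{-r_akx}$. Given
$\delta>0$, for large $R$ we have $|\varphi-q|\le\delta r_ak(1+x)$ on all of $\C^n$.
Normalize $P\ne0$ so that the maximum of $|P(z-Ra)|$ on $\{x=1\}$ is $1$. Then
\[
\norm{s_a}^2:=\sup|s_a|^2e^{-\varphi}\ge e^{-r_ak(1+2\delta)} .
\]
The maximum principle on the complex lines through $Ra$ gives $|P(z-Ra)|^2\le x^{r_ak}$
for $x\ge1$. So $\norm{s_a}$ is finite if $\delta<1$, and for $x\ge1$
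\[
|s_a(z)|^2e^{-\varphi(z)}\le\norm{s_a}^2
\exp\Big(r_ak\big(\log x-x+1+\delta(3+x)\big)\Big).
\]
Choose $\delta$ so small that $\log x-x+1+\delta(3+x)$ is bounded above by a negative
constant on $[t,\infty)$. Then, for large $R$,
\[
|s_a|e^{-\varphi/2}\le\frac{\norm{s_a}}{3\,\#I}\qquad\text{outside }R\,\mathcal E_a .
\]

Let $s=\sum s_a$ with $\max_a\norm{s_a}=1$. Outside $Q_R$ we have $|s|e^{-\varphi/2}\le1/3$.
A term of norm $1$ reaches that norm inside its own ellipsoid, and at such a point
$|s|e^{-\varphi/2}\ge2/3$. Hence the sum $V=\sum V_a$ is direct and has the required
properties.
\end{proof}

\subsection{Separation of the deformations}

Given a lift $F$ and a holomorphic map $s:\C^n\to\C^m$, write
$\norm s_F=\sup_z|s(z)|_{F(z)}$. A deformation along the orbits of $G$ does not change the
map. The next lemma shows that a sparse set of zeros excludes such deformations, uniformly.

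\begin{lem}\label{lem:separation}
For all $c,\ell>0$ there is $r>0$ with the following property. Let $F$ be a lift of
$f\in\B_c(X)$, and let $\norm s_F,\norm{s'}_F\le\e_0$. Suppose that $|s'-s|_F$ attains its
supremum at $z_0$, and that $s'-s$ vanishes at a point within distance $\ell$ of $z_0$. Then
\[
\sup_{|z-z_0|\le r}d_X\big([F+s](z),[F+s'](z)\big)\ge\frac{\norm{s'-s}_F}r .
\]
\end{lem}

\begin{proof}
Suppose that $(F_j,s_j,s'_j)$ is a counterexample for $r=j$. We may assume that $z_0=0$.
Multiplying the three maps by a holomorphic map $\C^n\to G$ changes nothing, so we may also
assume that $F_j$ is normalized. Put $\delta_j=\norm{s'_j-s_j}_{F_j}>0$ and
$t_j=(s'_j-s_j)/\delta_j$.

Along a subsequence, $\delta_j\to\delta$, and $F_j$, $s_j$, $t_j$ converge locally uniformly
to $F:\C^n\to W$, $s$, $t$. We have $\norm t_F=|t(0)|_{F(0)}=1$, and $t(\lambda)=0$ for some
$\lambda$. Put $Z=F+s$. For each $z$ choose $g_z\in G$ with $g_zF(z)\in W_0$. Then
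$g_zZ(z)$ and $g_z(Z+\delta t)(z)$ lie in the compact set $W_1$, and $g_zt(z)$ has maximum
norm at most $1$.

Suppose that $\delta>0$. Then $[Z+\delta t]=[Z]$, so $Z+\delta t=\gamma Z$ with
$\gamma:\C^n\to G$ holomorphic. Each $\gamma(z)$ sends a point of $W_1$ into $W_1$. The
action being proper, $\gamma$ is bounded, hence constant. The action being free,
$\gamma(\lambda)=1$. So $t=0$, a contradiction.

Suppose that $\delta=0$. On every compact set, the distance between $[F_j+s_j]$ and
$[F_j+s_j+\delta_jt_j]$ is $o(\delta_j)$. So $t$ is everywhere tangent to the orbit of $Z$.
That is, $t_i=\xi_iZ_i$ for a unique holomorphic map $\xi:\C^n\to\mathfrak a\otimes\C$.
The infinitesimal action is uniformly injective on $W_1$, so $\xi$ is bounded, hence
constant. It vanishes at $\lambda$, and again $t=0$.
\end{proof}

\subsection{Mean dimension}

Let $\mu$ be an ergodic measure on $M$, and write $A_i=A_i(\mu)$. Choose $f\in M$ satisfying
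the conclusion of Lemma~\ref{lem:gauss}, and a lift $F$. Fix $\tau>0$ and $L>0$, and let $R$
be large. If $A_i$ is positive definite, put $V_i=e^{h_i}V$, where $V$ is given by
Lemma~\ref{lem:sections} for $\varphi=\nu_i\circ F-2\re h_i$. Otherwise put $V_i=0$. The space
\[
\mathcal V=\{\,s\in V_1\times\dots\times V_m\mid s=0\text{ on }L\Z^{2n}\cap Q_R\,\}
\]
satisfies
\[
\dim_\C\mathcal V\ge(1-\tau)R^{2n}\sum_i\detp A_i-m\,(R/L+1)^{2n}.
\]

Put $\e_1=\min(\e_0,\e/C_0)$. By \eqref{eq:lip}, $s\mapsto[F+s]$ maps the ball
$\{\norm s_F\le\e_1\}$ of $\mathcal V$ continuously into $M^\e$. For $s$ and $s'$ in this
ball, $|s'-s|_F$ attains its supremum in $Q_R$, hence within distance $\ell=L\sqrt{2n}$ of
a point of $L\Z^{2n}\cap Q_R$. By Lemma~\ref{lem:separation}, the uniform distance between
$[F+s]$ and $[F+s']$ on $[-r,R+r]^{2n}$ is at least $\norm{s'-s}_F/r$. Gromov's lemma and
the invariance of $M^\e$ give
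\[
\dim_{\e'}(M^\e,d_{R+2r})\ge2\dim_\C\mathcal V\qquad\text{for }\e'<\e_1/r .
\]
Since $r$ does not depend on $R$, it follows that
\[
\mdim(M^\e)\ge2(1-\tau)\sum_i\detp A_i-2mL^{-2n}.
\]
Let $\tau\to0$ and $L\to\infty$, and take the supremum over $\mu$. This completes the proof
of Theorems~\ref{thm:local} and~\ref{thm:toric}.

\section{Projective spaces}

For $X=\PP^N$ we have $m=N+1$, and we take $\nu_i=\log|Z|^2$, so that $\theta_i=\omega$.
Write $H_f$ for the matrix of $f^*\omega$ and $A(\mu)$ for its mean. The condition
$f\in\B_1(\PP^N)$ reads $0\le H_f\le I$, and $(f^*\omega)^n/n!$ has density $\det H_f$.

\subsection{Volume density}

Integrating the definition of $\rho(n,N)$ shows that $\int\det H_f(0)\,d\mu\le\rho(n,N)$ for
every invariant probability measure on $\B_1(\PP^N)$. Equality holds for any limit of
averages over $Q_R$ of almost extremal maps. It therefore holds for some ergodic measure.

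To deduce Theorem~\ref{thm:proj} from Theorem~\ref{thm:toric}, it is thus enough to check that
\begin{equation}\label{eq:det}
\det A(\mu)=\int\det H_f(0)\,d\mu(f)\qquad\text{for ergodic }\mu .
\end{equation}
By Lemma~\ref{lem:gauss}, for almost every $f$ the form $H_f$ has a potential $\varphi$ such
that the plurisubharmonic functions $R^{-2}\varphi(R\,\cdot)$ converge locally uniformly to
$\pi A(\mu)[z]$. Monge--Amp\`ere measures converge weakly under such limits \cite{BT}, so
$\det H_f(R\,\cdot)$ tends weakly to $\det A(\mu)$. By the ergodic theorem it also tends to
the right-hand side of \eqref{eq:det}. This proves Theorem~\ref{thm:proj}.

\subsection{Estimates}

We prove Theorem~\ref{thm:rate}, which is now a statement about $\rho=\rho(n,N)$. Here
constants depend only on $n$.

If $N<n$, then $\det H_f=0$ and $\rho=0$. If $N\ge n$, compose
$(\wp(z_1),\dots,\wp(z_n))$ with the quotient map $(\PP^1)^n\to\PP^n\subset\PP^N$ by the
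symmetric group. The result is periodic and generically of rank $n$. Rescaling it shows
that $\rho>0$.

\medskip

For large $N$ we use theta functions, following \cite{T-pack}. For an integer $d$, a class
$j\in\Z/d\Z$ and $z=x+\ii\,y\in\C$, put
\[
\vartheta_j(z)=\sum_{a\equiv j}\exp\big(-\pi a^2/d+2\pi\ii\,az/\sqrt d\,\big).
\]
Expanding the squares and applying Poisson's formula to the sum over $a$ gives
\begin{align*}
e^{-2\pi y^2}\sum_j|\vartheta_j(z)|^2
&=\sum_{l\in\Z}e^{-\pi dl^2/2-2\pi\ii\,l\sqrt d\,x}
  \sum_{a\in\Z}e^{-2\pi(a/\sqrt d+y+l\sqrt d/2)^2}\\
&=\sqrt{d/2}\sum_{l,l'\in\Z}(-1)^{ll'd}\,e^{-\pi d(l^2+l'^2)/2}\,
  e^{2\pi\ii\sqrt d\,(l'y-lx)} .
\end{align*}
The last sum is $1+O(de^{-\pi d/2})$ in $C^2$ norm. For large $d$, the $\vartheta_j$
therefore define a map $\C\to\PP^{d-1}$ with $H=1+O(de^{-\pi d/2})$. Take
$d=\lfloor(N+1)^{1/n}\rfloor$. The Segre product of $n$ copies of this map sends $\C^n$ to
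$\PP^N$, with $H=I+O(de^{-\pi d/2})$. After rescaling we get $1-\rho\le Cde^{-\pi d/2}$.
Together with $\rho>0$, this gives $1-\rho\le e^{-c_nN^{1/n}}$ for all $N\ge n$.

\medskip

The other inequality is a quantitative form of Calabi's proof that $\PP^N$ contains no
flat disc \cite{Cal}, which was used in \cite{T-pack} to show $\rho(1,N)<1$.
Put $\delta=1-\rho$, and let $\mu$ be an invariant measure realizing $\rho$. The eigenvalues
of $H_f$ lie between $\det H_f$ and $1$. So $u_f=I-H_f$ satisfies
$\int\norm{u_f(z)}\,d\mu\le\delta$ for every $z$.

Let $r\ge1$, and put $w_f=\Pot(u_f(r\,\cdot))$. By Lemma~\ref{lem:pot}(i) and Fubini's
theorem, there is $f$ such that $w_f$ has $L^1$ norm at most $C\delta$ on the unit ball.
It is also bounded by $C$ and $C$-Lipschitz there, so $|w_f|\le C\delta^{1/(2n+1)}$ on that
ball. Choose the lift $F$ with $\log|F|^2=\pi|z|^2-r^2w_f(z/r)$. Then
\[
\big|\log|F(z)|^2-\pi|z|^2\big|\le\sigma:=Cr^2\delta^{1/(2n+1)}\qquad(|z|\le r).
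\]

Assume for the moment that $\sigma\le1$. The entire function
\[
K(z,w)=\sum_iF_i(z)\overline{F_i(\bar w)}-e^{\pi\sum z_jw_j}
\]
is bounded by $4e^{\pi r^2}$ for $|z|,|w|\le r$, and by $4\sigma e^{\pi r^2}$ if moreover
$w=\bar z$. Write $z=x+\ii\,y$ and $w=x-\ii\,y$ with $x,y\in\C^n$. The set $\{w=\bar z\}$
is then the set of real points. Apply the two-constants theorem to one variable at a time,
on the polydisc of radius $r'=r/(2\sqrt n)$ in $(x,y)$. It gives $\alpha=\alpha(n)>0$ such that
\begin{equation}\label{eq:K}
|K(z,w)|\le4\sigma^\alpha e^{\pi r^2}\qquad(|z|,|w|\le r'/2).
\end{equation}

Fix a lattice $\Lambda\subset\C^n$ with
$\sum_{0\ne\lambda\in\Lambda}e^{-\pi|\lambda|^2/2}\le1/2$. Take $r=CN^{1/(2n)}$, with $C$
so large that the ball of radius $r'/2$ contains $N+2$ points $\lambda_a$ of $\Lambda$.
Consider the two matrices of size $N+2$ with entries
\[
e^{\pi\langle\lambda_a,\lambda_b\rangle}\,e^{-\pi(|\lambda_a|^2+|\lambda_b|^2)/2}
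\qquad\text{and}\qquad
\langle F(\lambda_a),F(\lambda_b)\rangle\,e^{-\pi(|\lambda_a|^2+|\lambda_b|^2)/2}.
\]
The entries of the first have modulus $e^{-\pi|\lambda_a-\lambda_b|^2/2}$, so its
eigenvalues are at least $1/2$ by diagonal dominance. The second has rank at most $N+1$.
By \eqref{eq:K}, this forces
\[
4(N+2)\,\sigma^\alpha e^{\pi r^2}\ge1/2 .
\]
This inequality is also true when $\sigma>1$. It yields $\delta\ge e^{-C_nN^{1/n}}$, and
Theorem~\ref{thm:rate} is proved.

\subsection{Remarks}

The second inequality of Theorem~\ref{thm:local} is an equality for small $\e$. Indeed, an
ergodic measure on $M^\e$ lifts to an ergodic measure on the compact set of pairs $(f,g)$
with $f\in M$ and $\sup d_X(f,g)\le\e$. The geodesic homotopy from $f$ to $g$ shows that
$f^*\theta_i-g^*\theta_i$ has a bounded primitive. So the two marginals have the same mean
curvatures, and $v(M^\e)=v(M)$. The first inequality, applied to $M^\e$, gives the equality.

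For example, let $M$ consist of the translates of a holomorphic map $\psi$ from a complex
torus $T=\C^n/\Lambda$ to $\PP^N$, and let $\mathcal L=\psi^*\mathcal O(1)$. Then
\[
\mdim(M^\e)=\frac{2(N+1)\,\chi(T,\mathcal L)}{\operatorname{vol}(T)},
\qquad\chi(T,\mathcal L)=\frac{\mathcal L^n}{n!}.
\]

For targets other than $\PP^N$, volume density alone does not give the answer. Mean
dimension is subadditive under products, so Theorem~\ref{thm:rate} gives
$\beta_2(\PP^1\times\PP^1)=0<\beta_2(\PP^2)$, although both surfaces receive Brody maps of
positive volume density. We do not know which projective manifolds have $\beta_n(X)>0$
when $n\ge2$, nor what replaces $\sum\detp A_i$ when $X$ is not toric.

\end{document}
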